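# From the Two-Phase Euler Equations to the Rayleigh–Plesset Equation: the Non Smooth Case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global entropy solutions to the 3D isentropic Euler equations for a spherical gas bubble in a compressible liquid, for arbitrary radial data of finite energy. As the sound speed in the liquid diverges, a subsequence converges strongly, for all times, to a solution of the Euler equations in the bubble coupled with the Rayleigh–Plesset equation. Shocks, vacuum and ill-prepared data are allowed.

## 1. Introduction

The classical theory of the low Mach number limit [KM, MS] concerns smooth solutions and stops before shocks form. Colombo, Guerra and Schleper [CGS] went past this point in one space dimension. For a liquid slab surrounded by gas, they proved that entropy solutions converge for all times as the liquid becomes incompressible. Colombo and Guerra then treated nonlinear pressure laws in the liquid [CG1] and proved that the limit is unique [CG2]. These results need data of small total variation and a liquid that is almost incompressible from the start. Moreover, in one dimension the limit liquid can only translate rigidly.

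Here we drop both assumptions on the data, and we study the basic 3D configuration in which the limit liquid does flow. A gas fills the ball $r<R(t)$ and a liquid fills the rest of space. For radial motions,

$$
\begin{cases}
\partial_t(r^2\rho)+\partial_r(r^2\rho u)=0,\qquad \partial_t(r^2\rho u)+\partial_r(r^2\rho u^2)+r^2\partial_rp=0,\\
p=p_g(\rho)\ \text{ for } r<R(t),\qquad p=p_l(\rho)\ \text{ for } r>R(t),\\
u(t,R\pm)=\dot R,\qquad p(t,R-)-p(t,R+)=2\sigma/R ,
\end{cases}\tag{1.1}
$$

where $\sigma\ge0$ is the surface tension. The gas is polytropic and the liquid obeys Tait's law:

$$
p_g=\kappa\rho^\gamma,\quad 1<\gamma\le3;\qquad\qquad p_l=p_\infty+\frac{\eta^2}{n}(\rho^n-1),\quad n>3 .\tag{1.2}
$$

The constant $p_\infty>0$ is the ambient pressure and $\eta$ is the sound speed of the liquid at rest. For water, $n\approx7$. As $\eta\to\infty$, the expected limit is

$$
\begin{cases}
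\text{the Euler equations with } p=p_g(\rho)\text{ and } u(t,R-)=\dot R, & r<R(t),\\
\rho=1,\qquad u=R^2\dot R/r^2, & r>R(t),\\
R\ddot R+\tfrac32\dot R^2=P-p_\infty-2\sigma/R,\qquad P=p_g(\rho(t,R-)).
\end{cases}\tag{1.3}
$$

The last line is the equation of Rayleigh [Ra] and Plesset [Pl]. Systems of this type are used to compute the shocks inside collapsing bubbles [WR].

Formal expansions in $1/\eta$ are given in [PL]. The rigorous works we know on bubbles in a compressible inviscid liquid deal with linearized problems [SW, LS], or with small smooth data and a uniform gas pressure [Z]. Large radial entropy solutions were constructed for a single fluid in [LW, CP2, CW]. We are not aware of an earlier existence theorem of this kind for (1.1).

The following statement summarizes Theorems 2.3 and 2.4 and Corollary 2.5.

**Theorem 1.1.** *Consider radial data with bounded energy and a positive mass of gas.*

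1. *For all large $\eta$, problem (1.1) has an entropy solution defined for all $t\ge0$.*
2. *Along a subsequence $\eta\to\infty$, these solutions converge to a solution of (1.3). The interface converges locally uniformly. In both phases, the density and the velocity field $\sqrt\rho\,u$ converge strongly.*
3. *If the data are well prepared and the gas density also tends to zero, the whole family of interfaces converges to the solution of the classical Rayleigh–Plesset ordinary differential equation.*

No bound in $L^\infty$ or $BV$ is available, so we use compensated compactness. Three difficulties arise.

The first is the integrability of $\rho|u|^3$. For a single fluid, it is obtained by integrating the balance law of a special entropy from infinity [LPT, CP1]. Our gas is confined, and this balance law does not cross the interface. We use instead the interaction of that entropy with a second one, which detects the slowly moving part of the gas.

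The second is that the liquid may cavitate next to the interface. We then have no bound on $\dot R$, and we obtain compactness of $R$ from the tension in the liquid.

The third is that (1.3) is quadratic in the liquid velocity. Sound waves remaining near the bubble would therefore change the limit equation. We prove that they carry no energy, using interaction estimates for large waves and an identity of Morawetz type [Mo] for small ones.

The interaction inequality itself, Lemma 3.1, is a classical device going back to Bony and Varadhan; see [T, GP]. Fractional steps for isentropic flow were used in [DCL], and the entropy flux relative to a free boundary was used in [CHWY].

Section 2 contains the definitions and the precise statements. All proofs are in Section 3.

## 2. The Incompressible Limit of the Bubble Problem

We write $dV=r^2dr$. The superscript $o$ denotes initial data. The energy is

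$$
E=\int_0^R e_g\,dV+\int_R^\infty e_l\,dV+\frac{p_\infty R^3}{3}+\sigma R^2,\tag{2.1}
$$

$$
e_g=\frac{\rho u^2}{2}+\frac{p_g}{\gamma-1},\qquad e_l=\frac{\rho u^2}{2}+\eta^2\,\frac{\rho^n-1-n(\rho-1)}{n(n-1)} .
$$

Up to an additive constant, the pressure in each phase is a power law $\pi(\rho)=a\rho^\Gamma$, with $\Gamma=\gamma$ or $\Gamma=n$. Set
$$c=\sqrt{\pi'},\qquad k=\frac{2c}{\Gamma-1},\qquad \lambda=\frac{3-\Gamma}{2(\Gamma-1)} .$$
Let $\langle\cdot\rangle$ and $\langle\cdot\rangle_1$ be the averages over $s\in[-1,1]$ with weights $(1-s^2)^\lambda$ and $(1-s^2)^{\lambda+1}$. A function $\psi$, evaluated at $u+ks$, generates

$$
N^\psi=\rho\langle\psi\rangle,\qquad L^\psi=\rho c\langle s\psi\rangle=\pi\langle\psi'\rangle_1,\qquad F^\psi=uN^\psi+L^\psi,\qquad G^\psi=\pi\langle\psi'-u\psi''\rangle_1 .\tag{2.2}
$$

Here $(N^\psi,F^\psi)$ is a weak entropy pair [LPT] and $L^\psi$ is the flux across particle paths. The term $G^\psi=F^\psi-u\rho\,\partial_\rho N^\psi$ is the geometric source.

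Each density is extended by zero across the interface. The mass between $r$ and the interface is
$$m_g(t,r)=\int_r^\infty\rho_g\,dV\quad\text{in the gas},\qquad m_l(t,r)=\int_0^r\rho_l\,dV\quad\text{in the liquid}.$$

**Definition 2.1.** Let $R>0$, with $R,1/R\in L^\infty_{loc}([0,\infty))$, and let $Q\in L^1_{loc}([0,\infty))$. A *gas flow with wall $R$ and wall pressure $Q$* is a pair $(\rho,u)$, with $\rho\geq0$ vanishing for $r>R(t)$ and with energy locally bounded in time, such that:

1. for every $\zeta\in C^1_c([0,\infty)^2)$,
$$\iint(\rho\zeta_t+\rho u\zeta_r)\,dV dt+\int\rho^o\zeta(0,\cdot)\,dV=0;$$
2. for every $\phi\in C^1_c([0,\infty)^2)$ with $\phi(t,0)=0$,
$$\iint_{r<R}\Big(\rho u\phi_t+\rho u^2\phi_r+p_g\frac{(r^2\phi)_r}{r^2}\Big)dVdt+\int\rho^ou^o\phi(0,\cdot)\,dV=\int QR^2\phi(t,R)\,dt;$$
3. for every $\psi\in C^2$ with $\psi''$ compactly supported,
$$D^\psi=2rG^\psi-\partial_t(r^2N^\psi)-\partial_r(r^2F^\psi)$$
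is a finite measure on $\{t>0,\ r>0,\ m_g>0\}$, and it is nonnegative if $\psi$ is convex.

A *liquid flow* is defined in the same way on $r>R(t)$, using $p_l,e_l,m_l$, and with $-Q$ in place of $Q$ in point 2.

Point 1 encodes the kinematic condition. It also makes $m_g$ and $m_l$ continuous, so the sets in point 3 are open.

**Definition 2.2.** An *entropy solution to* (1.1) consists of $R$, a function $P\ge0$, a gas flow with wall pressure $P$, and a liquid flow with wall pressure $P-2\sigma/R$. We require that $E(t)\le E^o$ for a.e. $t$, and that each $D^\psi$ has total variation at most $E^o\|\psi''\|_\infty$.

A *solution to* (1.3) consists of $R\in W^{2,1}_{loc}$, a function $P\ge0$, and a gas flow with wall pressure $P$, such that the Rayleigh–Plesset equation holds a.e.

We first state the existence result, with estimates uniform in $\eta$. Set $\theta=(\gamma-1)/2$, $\vartheta=(n-1)/2$ and $\beta=1+\theta/\gamma$.

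**Theorem 2.3.** *Fix $\bar E,M>0$. There are $\eta_*,r_0,r_1>0$ with the following property. For $\eta\ge\eta_*$ and any data with $E^o\le\bar E$ and gas mass $M$, problem (1.1) has a global entropy solution. For all $T,\delta,\ell>0$ and $\varepsilon\in(0,1]$, it satisfies:*

1. $r_0\le R\le r_1$;
2. *in the gas,*
$$\int_0^TP^\beta dt+\int_0^T\!\!\int(\rho|u|^3+\rho^{\gamma+\theta})\,dVdt+\int_0^T\!\!\int_{r>\delta}\rho^{\gamma+1}dVdt\le C_{T,\delta};$$
3. *in the liquid,*
$$\int_0^T\!\!\int_{R<r<\ell}\Big(\frac{\rho|u|^3}{\eta}+\eta^2|\rho-1|^{n+\vartheta}\Big)dVdt\le C_{T,\ell},\qquad\int_0^T\!\!\int_{m_l<\varepsilon}\rho u^2\,dVdt\le C_T\,\varepsilon^{1/3}.$$

*The constants are independent of $\eta$ and of the particular data. Moreover, $\eta_*$ and the constants in points 1 and 3 depend on $\kappa$ and $M$ only through $\kappa M^\gamma$.*

The main result applies to these solutions, and to any others that obey the same bounds.

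**Theorem 2.4.** *Fix $R^o$ and the initial data of the gas. Along a sequence $\eta\to\infty$, let the data of the liquid be such that $E^o\le\bar E$ and*
$$\int_{R^o}^\infty\rho^o_lu^o_l\,dr\to R^oV^o$$
*for some $V^o\in\mathbb R$. Consider entropy solutions to (1.1) satisfying points 1–3 of Theorem 2.3 uniformly in $\eta$. Then, along a subsequence:*

1. *$R^\eta\to R$ in $L^\infty_{loc}$ and $P^\eta\rightharpoonup P$ in $L^\beta_{loc}$, with $R\in W^{2,\beta}_{loc}$;*
2. *in the gas, $\rho^\eta\to\rho_g$ in $L^\gamma_{loc}$ and $\sqrt{\rho^\eta}u^\eta\to\sqrt{\rho_g}u_g$ in $L^2_{loc}$;*
3. *in the liquid, $\rho^\eta\to\mathbf 1_{r>R}$ and $\sqrt{\rho^\eta}u^\eta\to R^2\dot R\,r^{-2}\mathbf 1_{r>R}$ in $L^2_{loc}$;*
4. *the limit solves (1.3) with $R(0)=R^o$ and $\dot R(0)=V^o$, and for a.e. $t$*
$$\int e_g\,dV+\frac{R^3\dot R^2}{2}+\frac{p_\infty R^3}{3}+\sigma R^2\le\liminf E^o;$$
5. *in the sense of distributions on $\{r>R(t)\}$,*
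$$p_l(\rho^\eta)\to p_\infty+\frac Rr\Big(P-\frac{2\sigma}{R}-p_\infty\Big)+\frac{\dot R^2}{2}\Big(\frac Rr-\frac{R^4}{r^4}\Big).$$

*The local spaces in points 2 and 3 refer to $dV\,dt$ on $[0,\infty)^2$.*

The number $V^o$ always exists along a subsequence. Thus the liquid may start with an arbitrary radial velocity of finite energy, and with pressures of order $\eta$.

We do not prove uniqueness for (1.1) or (1.3), which is why a subsequence appears. For fixed $\eta$, we do not claim that $R$ is continuous. When the gas is light, the limit is unique.

**Corollary 2.5.** *Let the gas start at rest with constant density $\mu$ and pressure $p^o$, so that $\kappa=p^o\mu^{-\gamma}$. Let the liquid start with $\rho=1$ and $u=V^o(R^o/r)^2$. As $\eta\to\infty$ and $\mu\to0$, in any way, the interfaces given by Theorem 2.3 converge in $L^\infty_{loc}$ to the solution of*
$$R\ddot R+\tfrac32\dot R^2=p^o(R^o/R)^{3\gamma}-p_\infty-2\sigma/R,\qquad R(0)=R^o,\quad\dot R(0)=V^o .$$

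## 3. Technical Details

We use three known results.

**(F1)** [LPT] If $\psi$ is convex, then $N^\psi$ is a convex function of $(\rho,\rho u)$.

**(F2)** [LPT, LPS] For bounded data, the planar system, with $r^2$ replaced by $1$, has a weak solution such that $\partial_tN^\psi+\partial_rF^\psi\le0$ for all convex $\psi$, initial time included, and $|u|+k$ never exceeds its initial supremum. This solution is a vanishing viscosity limit. It can therefore be taken invariant under $(r,u)\mapsto(-r,-u)$ when the data are.

**(F3)** [CP1, §§5–8] Fix a power law and an open set of the plane. Consider a sequence of states for which $\rho^{\Gamma+1}+\rho^{(3\Gamma-1)/2}+\rho|u|^3$ is bounded in $L^1_{loc}$, and $\partial_tN^\psi+\partial_rF^\psi$ is precompact in $H^{-1}_{loc}$ for each $\psi\in C^2_c$. Then a subsequence of $(\rho,\rho u)$ converges a.e.

The following bounds are read off (2.2), for a fixed pressure law. If $\psi''$ has compact support, then $|L^\psi|+|G^\psi|\lesssim\pi$. If $\psi$ has compact support, then all the functions (2.2) vanish unless $|u|\lesssim1+k$, and

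$$
|N^\psi|\lesssim\frac{\rho}{1+k},\quad|L^\psi|+|F^\psi|\lesssim\rho\quad\text{(gas)};\qquad|N^\psi|\lesssim1,\quad|F^\psi|\lesssim1+\rho^{(n+1)/4}\quad\text{(liquid)}.\tag{3.1}
$$

Under the first hypothesis of (F3), $N^\psi$ and $F^\psi$ are thus locally bounded in a Lebesgue space of exponent larger than $2$. By Murat's lemma [Mu], the second hypothesis then holds as soon as $\partial_tN^\psi+\partial_rF^\psi$ is locally bounded as a measure.

For $\psi^\sharp(\xi)=\xi|\xi|/2$, we have $L^\sharp=\pi\langle|u+ks|\rangle_1$ and $G^\sharp=\pi\langle ks\,\mathrm{sgn}(u+ks)\rangle_1$. Hence

$$
|N^\sharp|\lesssim\rho u^2+\pi,\qquad L^\sharp\approx\pi(|u|+k),\qquad F^\sharp\gtrsim\rho|u|^3+\pi k,\qquad0\le G^\sharp\le\pi k.\tag{3.2}
$$

Below, $\|\cdot\|$ is the total variation of a measure and $[w]=\operatorname{ess\,sup}_t\int|w|\,dr$.

**Lemma 3.1.** *On $(0,T)\times\mathbb R$, let $w_i,f_i,g$ be integrable and vanish for large $|r|$, with $[w_i]<\infty$. Assume that*
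$$\partial_tw_1+\partial_rf_1=s_1,\qquad\partial_tw_2+\partial_rf_2=s_2+g,$$
*where $s_1,s_2$ are finite measures. Assume also that each of the pairs $(w_1,f_2)$ and $(w_2,f_1)$ lies in dual Lebesgue spaces. Then, with $a=\int_r^\infty w_1$,*
$$\Big|\iint(w_1f_2-w_2f_1)-\iint ag\Big|\le2[w_1][w_2]+[w_1]\|s_2\|+[w_2]\|s_1\| .$$

*Proof.* Mollify all the functions and integrate the identity
$$\partial_t(aw_2)+\partial_r(af_2)=w_2f_1-w_1f_2+w_2\int_r^\infty s_1+as_2+ag .$$
Then remove the mollification. ∎

### Proof of Theorem 2.3

We build approximations depending on a time step $h$ and a cutoff $K$. We let first $h\to0$ and then $K\to\infty$. Estimates are on a fixed interval $[0,T]$, for $K$ large depending on $T$, $\eta$ and the data. A diagonal argument gives all times.

**Definition of the Algorithm.** Replace $r^2$ by a smooth, positive, nondecreasing function $A(r)$, equal to $r^2$ for $r\ge1/K$ and constant for $r\le0$. The gas now occupies the half line $r<R$. Wherever $|u|+k>K$ or $r\notin[1/K,K]$, replace the data by vacuum in the gas and by the rest state $(1,0)$ in the liquid. This does not increase the energy.

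At time $t_j=jh$ we are given $R(t_j)$, a wall speed $V_j\in[-K,K]$, and data with $|u|+k\le K$. We start from $V_0=0$ and perform four steps.

1. On $[t_j,t_{j+1}]$, move the wall with speed $V_j$. In each phase, pass to the frame of the wall, extend the data by reflection, and solve the planar system by (F2).
2. At time $t_{j+1}$, multiply $\rho$ by $\exp(-hu\,A'/A)$.
3. Where $|u|+k>K$, multiply both $u$ and $k$ by $K/(|u|+k)$.
4. Let $V_{j+1}$ be the projection on $[-K,K]$ of
$$V_j+h^{-1/2}\int_{t_j}^{t_{j+1}}\big(A(R)(P_g-P_l)-\sigma A'(R)\big)\,dt .$$

Here $P_g$ and $P_l$ are the weak traces at the wall of the momentum fluxes $\rho(u-V_j)^2+p$ in step 1. They are bounded in terms of $K$, and $P_g\ge0$. By symmetry, no mass crosses the wall. The energy flux in the frame of the wall is odd, so by the entropy inequality it points out of the fluid.

In step 1 we have $|u|+k\le3K$. The energy inequality gives a finite speed of propagation into the vacuum and into the rest state. The same holds for the whole algorithm.

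In step 3, $|u|+k$ lies between $K$ and $4K$. Under the scaling $(u,k)\mapsto z(u,k)$, the derivative of $N^\psi$ in $\log z$ is $\rho\langle2\psi/(\Gamma-1)+\xi\psi'\rangle$, where $\xi=u+ks$. For the energy this is comparable to $\rho K^2$, since $K\gg\eta$. So step 3 removes energy, and it changes $N^\psi$ by at most $C\|\psi\|_K$ times the energy removed, where
$$\|\psi\|_K=K^{-2}\sup_{|\xi|\le4K}\big(|\psi|+|\xi\psi'|\big).$$
Similarly, the projection in step 4 changes $\sqrt h\,V$ by at most $1/K$ times the amount it removes from $\sqrt h\,V^2/2$.

**The Limit $h\to0$.** Define $E$ as in (2.1), with $A\,dr$ in place of $dV$ and with $p_\infty\int_0^RA+\sigma A(R)$ as its last two terms. Let $\mathcal L(t)\ge0$ be the sum of the energy dissipated in step 1 and the energy removed in steps 3 and 4.

In both phases the energy flux is $F_e=u\rho\,\partial_\rho e$. The work done at the wall cancels against step 4, up to $O(h^{3/2})$ per time step. Summing over the two phases,

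$$
E(t)+\tfrac12\sqrt h\,V^2+\mathcal L(t)\le E^o+\int_0^t\!\!\int A'F_e\,dr\,dt-h\sum_{t_j\le t}\int A'F_e(t_j-)\,dr+O(\sqrt h).\tag{3.3}
$$

In particular, $\mathcal L$ is bounded uniformly in $h$. Since $\|\psi''\|_\infty\xi^2/2\pm\psi$ is convex, the production of $N^\psi$ in step 1 is bounded by $\|\psi''\|_\infty$ times the energy dissipation. Along a subsequence, the walls converge uniformly, and (F3) gives a.e. convergence of the states off the limit wall.

We also need convergence at the grid times. Away from the wall, the integrals of $\rho$, $\rho u$ and $e$ against a test function of $r$ have uniformly bounded variation in time. Along a subsequence, their oscillations on $[t-h,t+h]$ therefore tend to zero, except for countably many $t$. Thus, for a.e. $t$, the state at the next grid time converges weakly to the limit state at time $t$, and its energy converges. By strict convexity, it converges strongly.

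Hence the two integral terms in (3.3) cancel in the limit, and step 2 produces the geometric source. We obtain a bounded approximate solution, depending on $K$, with $|\dot R|\le K$ and the following properties.

* We have $E(t)+\mathcal L(t)\le E^o$. Since $\int_0^RA\ge-T/K$, both $\mathcal L$ and the fluid energies are at most $\bar E+o(1)$.
* Points 1 and 2 of Definition 2.1 hold with $A$ in place of $r^2$, up to measures of size $O(K^{-2})$ and $O(K^{-1})$ respectively. The wall pressures $P=P_g\geq0$ and $P_l$ are bounded functions, and $A(R)(P-P_l)-\sigma A'(R)$ is $O(K^{-1})$ in $L^1$.
* Off the wall, for $\psi\in C^{1,1}$,
$$\partial_t(AN^\psi)+\partial_r(AF^\psi)=A'G^\psi-D^\psi+Z^\psi.\tag{3.4}$$
Here $\|D^\psi\|\le\|\psi''\|_\infty\mathcal L(T)$, $\|Z^\psi\|\lesssim\|\psi\|_K$, and $D^\psi\ge0$ for convex $\psi$.

Until further notice, the constants are independent of $K$ and $\eta$, and the masses $m_g,m_l$ are computed with $A\,dr$.

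**Bounds on the Interface.** By Hölder's inequality, a set of volume $v$ contains a mass of gas at most $(4\bar E/\kappa)^{1/\gamma}v^{1-1/\gamma}$. Choose $r_0$ so that this equals $M/8$ for $v=r_0^3$.

For large $K$, the interval $(-K,r_0)$ has volume less than $r_0^3$. Testing the mass equation with $\min(1,r^-/K)$ shows that the mass in $r<-K$ is $O(1/K)$. Only $o(1)$ of the mass is lost, so
$$m_g(t,r_0)>M/2 .$$
In particular $R>r_0$. The energy then gives $R\le r_1$ and $\mathcal L\le E^o$. We fix $\eta_*\geq1$ such that
$$\eta_*^2/n\ge1+p_\infty+2\sigma/r_0 .$$

**Weights Depending on the Mass.** Let $m$ be $m_g$ or $m_l$, and let $b\in C^1$ vanish near $0$. Then

$$
\partial_t\big(b(m)AN^\psi\big)+\partial_r\big(b(m)AF^\psi\big)=\pm b'(m)\rho A^2L^\psi+b(m)A'G^\psi+Y,\tag{3.5}
$$

with the plus sign in the liquid and the minus sign in the gas, and with
$$\|Y\|\lesssim(\|b\|_\infty+\|b'\|_{L^1})(\|\psi''\|_\infty+\|\psi\|_K).$$

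To see this, mollify (3.4) and $m$, multiply by $b$ of the mollified $m$, and pass to the limit. All functions are bounded, and $b(m)$ vanishes near the wall. We have $m_r=\pm\rho A$. Also $m_t=\mp\rho uA$, up to a term dominated by $\omega(dt)\,dr$ with $\|\omega\|\lesssim K^{-2}$. This term contributes at most $\|\omega\|\,\|b'\|_{L^1}K^2\|\psi\|_K$, because $|N^\psi|\le\rho K^2\|\psi\|_K$.

**Estimates in the Gas.** Let $I=\int\rho_lu_l\,dr$, which is bounded in terms of the energy. Testing the momentum equation of the liquid with $r^{-2}$ gives, up to a measure of size $O(1/K)$,

$$
\dot I=P-p_\infty-\frac{2\sigma}{R}-\int\frac{2\rho_lu_l^2}{r}\,dr.\tag{3.6}
$$

Hence $\int_0^TP\,dt\lesssim1$.

Take $\delta<r_0$ and a cutoff $\zeta(r)$ equal to $0$ for $r\le\delta/2$ and to $1$ for $r\ge\delta$. Subtract (3.5) with $\psi=\xi$ from the momentum equation of the gas, and test with $g(t)\zeta/r^2$, where $g\in C_c^1(0,T)$. Up to $O(\|g\|_\infty/K)$,

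$$
\int gP\,dt=\iint g\zeta\,b'(m)\,p\rho\,dVdt+\iint(1-b)\Big(g'\zeta\rho u+g\zeta'(\rho u^2+p)-\frac{2g\zeta\rho u^2}{r}\Big)dr\,dt.\tag{3.7}
$$

Letting $g\uparrow1$ and $b'\uparrow1$ on $(0,M)$, we find

$$
\iint_{r>\delta}\rho^{\gamma+1}\,dVdt\le C_\delta.\tag{3.8}
$$

We next bound the flux $L^\sharp$. Choose:

* $\psi_1\in C_c^\infty$, with $0\le\psi_1\le1$ and $\psi_1=1$ on $[-\Lambda,\Lambda]$;
* a nonzero smooth function $b_1\ge0$ supported in $(M/8,M/4)$;
* a smooth function $b_2$ supported in $(0,M/2)$, equal to $1$ on $[M/8,M/4]$ and nonincreasing beyond $M/4$.

Apply Lemma 3.1 to the balance laws (3.5) for
$$w_1=b_1(m)AN^{\psi_1},\qquad w_2=b_2(m)AN^\sharp,\qquad\text{with}\quad g=-b_2'(m)\rho A^2L^\sharp .$$
Everything is supported in $r_0\le r\le r_1$. The sources $s_1,s_2$ are bounded by (3.8), since $G^\sharp\lesssim\rho^{\gamma+\theta}$ and $\theta\le1$. Moreover, $|u|\lesssim1+k$ wherever $N^{\psi_1}\ne0$. So (3.1) and (3.2) give
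$$|w_1f_2-w_2f_1|\lesssim|N^{\psi_1}L^\sharp-N^\sharp L^{\psi_1}|\lesssim1+\rho^{\gamma+1}.$$
Therefore $\iint ag\lesssim1$.

Where $m<M/8$, we have $a=0$. Where $m>M/4$, we have $a=\int w_1\,dr$. This is bounded below by a positive constant if $\Lambda$ is large, because the mass with $|u|+k>\Lambda$ is $O(\Lambda^{-2})$. Thus
$$\iint_{m>M/4}|b_2'|L^\sharp\rho\,dVdt\lesssim1 .$$

Now let $b$ be nondecreasing, zero near $0$, and equal to $1$ for $m\ge M/4$. Integrate (3.5) for $\psi^\sharp$, with the weight equal to $b$ on $[0,M/4]$ and to $b_2$ beyond. This gives, uniformly in $b$,

$$
\iint b'(m)L^\sharp\rho\,dVdt\lesssim1.\tag{3.9}
$$

Next, test (3.5), for $\psi^\sharp$ and this $b$, with $(r-1/K)_+$. Since $G^\sharp\ge0$, (3.9) yields $\iint_{r>1/K}bF^\sharp dVdt\lesssim1$. Letting $b\uparrow1$, we get
$$\iint_{r>1/K}(\rho|u|^3+\rho^{\gamma+\theta})\,dVdt\lesssim1 .$$

Finally, let $b'$ concentrate at $m=0$ in (3.7), for fixed $K$. The last integral tends to zero, because it involves a vanishing mass of gas with bounded velocity. Since $p^\beta\lesssim L^\sharp$, Hölder's inequality and (3.9) give

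$$
\int gP\,dt\lesssim\|g\|_{L^{\beta'}}+\|g\|_\infty/K.\tag{3.10}
$$

**Estimates in the Liquid.** Put $U=u/\eta$ and $\mathcal E=e_l/\eta^2$. In this paragraph, $N,L,F,G,\pi,k$ are computed for $\eta=1$, at the state $(\rho,U)$. Then (3.4) and (3.5) hold with $F,L,G$ multiplied by $\eta$, and with measures of size $O(\eta^{-2})$. Also $\int\mathcal E\,dV\lesssim\eta^{-2}$.

Take $\psi=\psi^\sharp-\alpha\xi$, with $\alpha=\langle|s|\rangle/\vartheta$. Then $N$ vanishes with its gradient at the rest state, and (F1) gives $|N|\le\mathcal E$. Let $\tilde F,\tilde L,\tilde G$ be obtained by subtracting from $F,L,G$ their common value at rest. Identity (3.5) remains true for these functions. All three are $O(\mathcal E)$ near the rest state, since the gradient of an entropy flux vanishes where that of the entropy does. Away from the rest state, $\mathcal E\gtrsim1+\rho U^2+\rho^n$. So (3.2) gives
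$$\tilde G\ge-C\mathcal E,\qquad\tilde F\ge C^{-1}\big(\rho|U|^3+|\rho-1|^{n+\vartheta}\big)-C\mathcal E .$$

We claim that $\tilde L\gtrsim\min(U^2,1)$. The function $\tilde L(\rho,0)$ is strictly convex in $\pi$ and has a double zero at $\rho=1$. It is therefore nonnegative, and bounded below by a positive constant for $\rho\le1/2$. Moreover,
$$\tilde L(\rho,U)-\tilde L(\rho,0)=\pi\big\langle|U+ks|-|ks|\big\rangle_1\gtrsim\pi\min(U^2/k,|U|),$$
which proves the claim for $\rho\ge1/2$.

Test (3.5) with $\min(r,\ell)$, where $\ell>r_1$, taking $b$ nondecreasing from $0$ to $1$. We obtain
$$\iint_{r<\ell}b\,\big(\rho|U|^3+|\rho-1|^{n+\vartheta}\big)dVdt+\iint b'\min(U^2,1)\,\rho\,dVdt\lesssim\eta^{-2}.$$
Letting $b\uparrow1$ gives the first bound in point 3.

Letting $b'\to\varepsilon^{-1}\mathbf 1_{(0,\varepsilon)}$ gives $\iint_{m_l<\varepsilon}\rho\min(u^2,\eta^2)\,dVdt\lesssim\varepsilon$. The set $\{m_l<1\}$ is bounded in $r$, because $\{\rho<1/2\}$ has bounded volume in the liquid. The second bound in point 3 now follows from
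$$u^2\le\Lambda^2\min(u^2,\eta^2)+\frac{|u|^3}{\Lambda\eta},\qquad\Lambda=\varepsilon^{-1/3}.$$

**Convergence of the Interface.** From now on $\eta$ is fixed, and constants may depend on it. By the energy bound and the mass equations, along a subsequence $K\to\infty$ the densities and momenta converge weakly, and $m_g^K\to m_g$, $m_l^K\to m_l$ locally uniformly. Define
$$R(t)=\sup\{r:m_l(t,r)=0\}.$$
Since $m_l^K(t,R^K)=0$, we have $\limsup R^K\le R$. We show that $R^K\to R$ in $L^1(0,T)$.

Let $X(t)=\int_0^\infty(1-m_l/\varepsilon)_+dr$. Then $X\ge R$ and $m_l(t,X)\le\varepsilon$. The limit mass equation gives
$$|\dot X|=\varepsilon^{-1}\Big|\int_{m_l<\varepsilon}\rho u\,dV\Big|\lesssim\varepsilon^{-1/2}.$$

Test the approximate momentum equation of the liquid with $(X-r)_+/r^2$, writing $p_l=\pi-(\eta^2/n-p_\infty)$. The constant part of the pressure joins the wall term, which becomes
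$$\int\big(P_l+\eta^2/n-p_\infty\big)(X-R^K)_+\,dt .$$
By the choice of $\eta_*$, the first factor is at least $1$, up to $O(1/K)$ in $L^1$. With $B=\{R^K<r<X\}$, we get
$$\int_0^T(X-R^K)_+dt\lesssim\sup_t\int_B\rho|u|\,dV+\iint_B\big(\varepsilon^{-1/2}\rho|u|+\rho u^2+\rho^n\big)dVdt+o(1).$$
At each time, $B$ contains a mass at most $\varepsilon+o(1)$. By Hölder's inequality and point 3, the right side is at most $C\varepsilon^{1/6}+o(1)$. Hence $(R-R^K)_+\to0$ in $L^1$, as required.

**The Limit $K\to\infty$.** Compact subsets of $\{m_g>0\}$ and $\{m_l>0\}$ lie in the corresponding phase for large $K$. There, (3.4), the estimates above and (F3) give a.e. convergence of $(\rho,\rho u)$. On $\{m_g=0\}$ and $\{m_l=0\}$, the corresponding density tends to zero in $L^1_{loc}$. By the higher integrability, $\rho u^2$ and $\pi$ converge in $L^1_{loc}$ for $r>0$, interface included. The mass of gas near and to the left of $r=0$ is uniformly small.

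By (3.10), the $P^K$ are equi-integrable, and any weak limit $P$ is bounded in $L^\beta$. Since $R^K\to R$ in measure, the wall terms converge.

This proves point 1 of Definition 2.1. It also proves point 2 for test functions vanishing near $r=0$. The general case follows by cutoff and dominated convergence, since $\phi(t,0)=0$ and $\rho u^2+p$ is integrable.

If $\psi''$ has compact support, then $\|\psi\|_K\to0$. So (3.4) gives point 3 of Definition 2.1, with the required bound on $D^\psi$. The energy inequality and the estimates pass to the limit by Fatou's lemma. ∎

### Proof of Theorem 2.4

We omit the superscript $\eta$ on the fluid variables, and constants are independent of $\eta$. Until the last paragraph we consider only the liquid. We use $U$, $\mathcal E$ and the functions (2.2) for $\eta=1$, as above. We also set
$$j=\rho u,\qquad q=\eta(\rho-1),\qquad\varpi=\frac{\rho^n-1}{n},\qquad\varphi=-\int_r^\infty j\,dr'.$$

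**The Interface.** Since $(\rho-1)^2\lesssim\mathcal E$, the function $q$ is bounded in $L^\infty_tL^2(r>R^\eta)$. For a cutoff $\zeta(r)$ equal to $1$ on $[0,r_1]$, it follows that
$$\int\zeta\rho\,dV=\int\zeta\,dV-(R^\eta)^3/3+O(1/\eta).$$
The left side is uniformly Lipschitz in time. So, along a subsequence, $R^\eta\to R$ in $L^\infty_{loc}$, with $R$ Lipschitz and $R(0)=R^o$. Moreover, $\rho\to\mathbf 1_{r>R}$ in $L^2_{loc}$ and $m_l\to(r^3-R^3)_+/3$. Hence the entropy conditions hold on any compact subset of
$$\Omega=\{t>0,\ r>R(t)\}$$
for $\eta$ large.

The function $j\mathbf 1_{\rho\le2}$ is bounded in $L^\infty_tL^2(dV)$, while $j\mathbf 1_{\rho>2}$ is $O(1/\eta)$ in $L^\infty_tL^1(dV)$. With Hardy's inequality, this gives

$$
|\varphi|\lesssim1,\qquad|\varphi(t,r)-\varphi(t,r')|\lesssim|r-r'|^{1/2}+\frac1\eta,\qquad\int_{r_0}^\infty\varphi^2dr\lesssim1.\tag{3.11}
$$

Test functions equal to $g(t)/r^2$ for large $r$ are admissible in the momentum equation. This follows by cutoff, since $|\varpi|\lesssim\mathcal E^{1/2}+\mathcal E$. Thus (3.6) holds exactly for $I^\eta=\int j\,dr$, with its initial value. Likewise, locally in $\Omega$,

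$$
\partial_t\varphi=-\rho u^2-\eta^2\varpi+\int_r^\infty\frac{2\rho u^2}{r'}\,dr'.\tag{3.12}
$$

Since $P^\eta\ge0$, (3.6) shows that $P^\eta$ is bounded in $L^1_{loc}$ and $I^\eta$ in $BV_{loc}$. We may assume that $I^\eta\to I$ in $L^2_{loc}$.

**Large Waves Carry No Energy.** Describe the state by $(\rho,\rho^{1/3}U)\in[0,\infty)\times\mathbb R$, and put
$$W=\mathcal E+\rho|U|^3+|\rho-1|^{n+\vartheta}.$$
Call a continuous function $f$ of the state *negligible* if $f=o(W)$ both at the rest state and at infinity. We claim that

$$
\eta^2f\to0\ \text{ in }L^1_{loc}(\Omega)\qquad\text{for every negligible }f.\tag{3.13}
$$

Fix $\zeta\in C_c^\infty(\Omega)$. Let $\nu^\eta$ be the image of the measure $\eta^2\zeta^2r^4\,dr\,dt$ under the state. By point 3 of Theorem 2.3, $\int W\,d\nu^\eta\lesssim1$. Along a subsequence, $\nu^\eta$ converges vaguely to a measure $\nu$ on the complement of the rest state, and $\int f\,d\nu^\eta\to\int f\,d\nu$ for negligible $f$. It suffices to show that $\nu=0$.

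At rest, the interval $(U-k,U+k)$ is $(-1/\vartheta,1/\vartheta)$. Take smooth functions $\psi_1,\psi_2\ge0$ with disjoint compact supports outside its closure, the first support lying to the left of the second. The corresponding $N_i,F_i,G_i$ vanish near the rest state and are $O(\mathcal E)$.

Apply Lemma 3.1 with $w_i=\zeta r^2N_i$, $f_i=\eta\zeta r^2F_i$ and $g=0$. Here $[w_i]\lesssim\eta^{-2}$ and $\|s_i\|\lesssim\eta^{-1}$, so
$$\int(N_1F_2-N_2F_1)\,d\nu^\eta=O(\eta^{-2}).$$
The integrand is negligible by (3.1). It equals
$$\rho^2c\,\big\langle\big\langle(s'-s)\,\psi_1(U+ks)\,\psi_2(U+ks')\big\rangle\big\rangle\ge0,$$
and it is positive if neither $\psi_i$ vanishes identically on $(U-k,U+k)$. Using countably many pairs, we conclude that $\nu$ is concentrated on
$$\mathcal T=\{|U|+k\le1/\vartheta\}\cup\{\rho=0\}.$$

Next, take $\psi\in C^\infty_c$ equal to $\xi^2/2-1/(n-1)$ on $[-2/\vartheta,2/\vartheta]$. Where $|U|+k\le2/\vartheta$, we have $N+1/n=\mathcal E$, $F=(\mathcal E+\varpi)U$ and $G=0$. Apply Lemma 3.1 to
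$$(w_1,f_1)=\zeta r^2\big(\rho U,\ \eta(\rho U^2+\varpi)\big),\qquad(w_2,f_2)=\zeta r^2\big(N+1/n,\ \eta F\big).$$
By (3.1) and point 3, $w_2$ is bounded and $w_1,f_2\in L^2$. We have
$$[w_1]\lesssim\eta^{-1},\qquad\|s_1\|\lesssim1,\qquad[w_2]\lesssim\eta^{-2},\qquad\|s_2\|\lesssim\eta^{-1}.$$
Therefore $\int\Delta\,d\nu^\eta=O(\eta^{-1})$, where
$$\Delta=\rho UF-(\rho U^2+\varpi)(N+1/n).$$
The function $\Delta$ is cubic near the rest state and is $O(\mathcal E)$ at infinity, by (3.1). So it is negligible, and $\int\Delta\,d\nu=0$.

It remains to check that $\Delta>0$ on $\mathcal T$, except at rest. At vacuum, $\Delta=1/n^2$. At the other points, $\Delta=\varpi(\rho U^2-\mathcal E)$ with $\rho<1$, so that $\varpi<0$. Let $\tau=1/\rho$ and $S(x)=x^{-(n+1)/2}$. Then $|U|\le(1-\rho^\vartheta)/\vartheta=\int_1^\tau S$. Since $S$ is decreasing,
$$\frac{U^2}{2}\le\int_1^\tau\!\!\int_1^xS(x)S(y)\,dy\,dx<\int_1^\tau\!\!\int_1^xS(y)^2\,dy\,dx=\frac{\mathcal E(\rho,0)}{\rho}.$$
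Thus $\rho U^2<\mathcal E$ and $\Delta>0$. Hence $\nu=0$, and (3.13) follows.

**Small Waves Carry No Energy.** Since $n>3$, the functions
$$\rho U^2-(\rho U)^2,\qquad(\sqrt\rho-\rho)^2U^2,\qquad(\rho-1)\varpi-(\rho-1)^2$$
are negligible. In particular, $j^2$ is bounded in $L^1_{loc}(\Omega)$. Below, an overline denotes the weak limit as a measure on $\Omega$, along a subsequence.

Take an odd smooth $\psi$, with $\psi''$ compactly supported, that is a cubic polynomial on $[-2/\vartheta,2/\vartheta]$. Its two coefficients can be chosen so that, near the rest state,
$$N=\frac{\rho U(\rho^{2\vartheta}-1)}{2\vartheta}+O(|U|^3).$$
Subtract from $F$ and $G$ their common value at rest. Up to negligible functions, the results are
$$2\tilde F=(\rho-1)^2+(\rho U)^2,\qquad2\tilde G=(\rho-1)^2-(\rho U)^2 .$$
Multiply the balance law
$$\partial_t(r^2N)+\eta\,\partial_r(r^2\tilde F)=2\eta r\tilde G+O(\eta^{-2})$$
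by $2\eta$. Since $|N|\lesssim\mathcal E$, the time derivative disappears in the limit, and (3.13) gives

$$
\partial_r\big(r^2\,\overline{q^2+j^2}\big)=2r\,\overline{q^2-j^2}.\tag{3.14}
$$

Now multiply the mass equation by $\varphi$ and use (3.12):
$$\partial_t\big(r^2(\rho-1)\varphi\big)+\partial_r(r^2j\varphi)=r^2\Big(\rho u^2-\eta^2(\rho-1)\varpi+(\rho-1)\int_r^\infty\frac{2\rho u^2}{r'}dr'\Big).$$
This is justified by mollification. Indeed, for fixed $\eta$, point 3 gives $\rho\in L^{n+\vartheta}_{loc}$ and $j\in L^2_{loc}$, and it puts $\varphi_t$ in the dual of $L^{n+\vartheta}$ locally. Passing to the limit here and in $\partial_r\varphi^2=2j\varphi$, we get

$$
\partial_r\big(r^2\,\overline{j\varphi}\big)=r^2\,\overline{j^2-q^2},\qquad\partial_r\overline{\varphi^2}=2\,\overline{j\varphi}.\tag{3.15}
$$

Consider the nonnegative measure
$$H=\overline{r^2q^2+(rj+\varphi)^2}=r^2\,\overline{q^2+j^2}+2r\,\overline{j\varphi}+\overline{\varphi^2}.$$
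By (3.14) and (3.15),
$$\partial_rH=2r\,\overline{q^2-j^2}+\frac2r\,\partial_r\big(r^2\,\overline{j\varphi}\big)=0 .$$
On the other hand, $H$ has finite mass on $\Omega\cap\{t<T\}$. This follows from the energy bound, from $\overline{j^2}=\overline{\rho u^2}$, and from (3.11). As $\Omega$ extends to $r=\infty$, we must have $H=0$. That is,

$$
q\to0\qquad\text{and}\qquad\partial_r(r\varphi)=rj+\varphi\to0\qquad\text{in }L^2_{loc}(\Omega).\tag{3.16}
$$

**The Limit.** By (3.11), $\varphi(t,R(t)+\delta)=-I^\eta(t)+O(\delta^{1/2})+o(1)$. Together with (3.16), this yields $r\varphi\to-RI$ in $L^2_{loc}(\Omega)$, and then $j\to RI/r^2$ in the same space. The limit of the mass equation gives $I=R\dot R$. By (3.13), $\sqrt\rho\,u$ has the same limit as $j$.

The liquid in $r<R(t)+\delta$ has mass $O(\delta)+o(1)$. By point 3 of Theorem 2.3, its kinetic energy, integrated in time, is $O(\delta^{1/3})+o(1)$. This proves point 3 of the present theorem. Since the energy also controls large $r$,
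$$\int\frac{2\rho u^2}{r}\,dr\to\int_R^\infty\frac{2R^4\dot R^2}{r^5}\,dr=\frac{\dot R^2}{2}\qquad\text{in }L^1_{loc}(dt).$$

We may assume that $P^\eta\rightharpoonup P$ in $L^\beta_{loc}$. Then (3.6) becomes

$$
R\dot R(t)=R^oV^o+\int_0^t\Big(P-p_\infty-\frac{2\sigma}{R}-\frac{\dot R^2}{2}\Big)dt'.\tag{3.17}
$$

This is the Rayleigh–Plesset equation with $\dot R(0)=V^o$, and it shows that $R\in W^{2,\beta}_{loc}$. Passing to the limit in (3.12), we get
$$p_l-p_\infty\to\frac1r\,\frac{d}{dt}(R^2\dot R)-\frac{R^4\dot R^2}{2r^4},$$
which is point 5, by (3.17).

In the gas, $m_g^\eta$ converges locally uniformly along a subsequence. Where its limit is positive, (F3) applies, thanks to point 2 of Theorem 2.3 and the bound on $D^\psi$. Elsewhere the density tends to zero. The higher integrability gives point 2. The wall term converges because $R^\eta$ converges uniformly and $P^\eta$ weakly. So the limit is a gas flow with wall $R$ and wall pressure $P$.

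The energy inequality follows by lower semicontinuity, the kinetic energy of the limit liquid being $R^3\dot R^2/2$. ∎

### Proof of Corollary 2.5

Neither $E^o$ nor $\kappa M^\gamma$ depends on $\mu$, so points 1 and 3 of Theorem 2.3 hold uniformly. The analysis of the liquid above used only these points, the bound on $P^\eta$ in $L^1_{loc}$ being a consequence of (3.6). Thus any sequence $(\eta,\mu)\to(\infty,0)$ has a subsequence along which the liquid converges as before, and $P^\eta$ converges weakly to a measure $P$.

Let
$$\bar p(R)=p^o(R^o/R)^{3\gamma},\qquad\Phi(R)=\frac{R^3\bar p(R)}{3(\gamma-1)} .$$
By Jensen's inequality, the internal energy of the gas is at least $\Phi(R^\eta)$. Hence $\Theta^\eta=\int e_g\,dV-\Phi(R^\eta)$ satisfies
$$0\le\int(\rho u^2+3p_g)\,dV-(R^\eta)^3\bar p(R^\eta)\le6\,\Theta^\eta .$$

Test the momentum equation of the gas with $g(t)\,r$. The term $\int\rho u\,r\,dV$ is $O(\mu^{1/2})$. If $\Theta$ is a weak* limit of $\Theta^\eta$, we obtain
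$$0\le R^3\big(P-\bar p(R)\big)\le6\,\Theta .$$
In particular, $P$ is a bounded function and (3.17) holds.

Let $\mathcal H=R^3\dot R^2/2+\Phi(R)+p_\infty R^3/3+\sigma R^2$. By (3.17), $\dot{\mathcal H}=R^2\dot R\,(P-\bar p(R))$. The energy inequality gives $\mathcal H(t)+\Theta(t)\le E^o=\mathcal H(0)$. Hence $\Theta(t)\le C\int_0^t\Theta$, so $\Theta=0$ and $P=\bar p(R)$. The resulting Cauchy problem has a unique solution, and so the whole family converges. ∎
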